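\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bbf}{\mathbf{f}}
\newcommand{\bbg}{\mathbf{g}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sol}{sol}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}

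\title[Undecidability of commonness in rank 2]{On the undecidability of commonness for rank-2 systems of linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm can decide whether a pair of linear equations with integer coefficients is common over $\F_p$ for all large primes $p$. Single equations have a simple classification, so the number of equations is best possible. This answers a question of Dong, Li and Zhao in the negative. We also determine, in every rank, which systems have nonnegative solution density for all real weights.
\end{abstract}

\maketitle

\section{Introduction}

A graph is \emph{common} if random two-colourings of a large clique asymptotically minimise the number of its monochromatic copies. The triangle is common~\cite{goodman} and $K_4$ is not~\cite{thomason}. The stronger \emph{Sidorenko} property asks that random graphs minimise the number of copies at every edge density. Sidorenko~\cite{sid93} conjectured that all bipartite graphs have it, and a counterexample has recently been announced~\cite{openai}.

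Saad and Wolf~\cite{sw17} posed the corresponding problems for linear equations. Let $\Psi$ be a $t\times k$ system, that is, a system of $t$ independent homogeneous linear equations in $k$ variables, and let $\sol(\Psi;\F_p^n)$ be its set of solutions in $(\F_p^n)^k$. For $f:\F_p^n\to\R$ put
\[
T_\Psi(f):=\E_{x\in\sol(\Psi;\F_p^n)}f(x_1)\cdots f(x_k).
\]
The system is \emph{common} over $\F_p$ if
\[
T_\Psi(f)+T_\Psi(1-f)\ge 2^{1-k}
\]
for all $n$ and all $f:\F_p^n\to[0,1]$, and it is \emph{Sidorenko} if $T_\Psi(f)\ge(\E f)^k$ for all such $f$. It is \emph{locally Sidorenko}~\cite{A22} if for each $\alpha\in(0,1)$ there is $\delta>0$ such that the last inequality holds whenever $\E f=\alpha$ and $\|f-\alpha\|_\infty\le\delta$. We write $s(\Psi)$ for the least number of variables in a nontrivial equation implied by $\Psi$.

By work of Cameron, Cilleruelo and Serra~\cite{ccs07}, Saad and Wolf~\cite{sw17}, and Fox, Pham and Zhao~\cite{fpz}, a single equation with nonzero coefficients is common if and only if its length is odd or its coefficients split into pairs with sum zero. Fox, Pham and Zhao asked for a characterisation of common systems, and much of the later work has been on the next case, that of two equations~\cite{A22,AL24,DLZ24,KLM22,KLM23,KLP}. For large $p$, Kam\v{c}ev, Liebenau and Morrison~\cite{KLM22} proved that nondegenerate $2\times4$ systems are uncommon. Altman and Liebenau~\cite{AL24} and, independently, Dong, Li and Zhao~\cite{DLZ24} extended this to all $2\times k$ systems with $k\ge4$ even and $s(\Psi)=k-1$. Dong, Li and Zhao also settled all but two of the irredundant $2\times5$ systems with integer coefficients: those on an explicit list are common for all $p$, and the others are uncommon for all large $p$. They then asked the following.

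\begin{ques}[\cite{DLZ24}]\label{q:dlz}
Which $2\times k$ systems are common when $k\ge7$ is odd? Is there a method that classifies them for all odd $k$ at once?
\end{ques}

Our main theorem shows that there is no such method, for odd or for even $k$. Recall that a system is \emph{translation-invariant} if the coefficients of each equation sum to zero. Turing machines are always started on a blank tape.

\begin{thm}\label{thm:main}
There is an algorithm which, given a Turing machine $\cM$, a rational $\eps\in(0,1/4]$ and $\iota\in\{0,1\}$, outputs an integer $p_0$ and a translation-invariant $2\times k$ system $\Psi$ with integer coefficients, such that $k\equiv\iota\pmod 2$, $s(\Psi)\ge(1-\eps)k$, and the following hold.
\begin{enumerate}
\item If $\cM$ does not halt, then $\Psi$ is common and locally Sidorenko over $\F_p$ for every prime $p\ge p_0$. Moreover, for these $p$ we have $T_\Psi(f)\ge(\E f)^k$ for all $f:\F_p^n\to[0,1]$ with $\E f\ge\eps$.
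\item If $\cM$ halts, then for every sufficiently large prime $p$ the system $\Psi$ is neither common nor locally Sidorenko over $\F_p$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
It is undecidable whether a given pair of integer equations is common over $\F_p$ for all large $p$, and likewise for the local Sidorenko property. Furthermore, there is no computable function $\Psi\mapsto p_\Psi$ such that every pair $\Psi$ which is uncommon for all large $p$ is uncommon for all $p\ge p_\Psi$.
\end{cor}

The closest earlier results of this kind are due to Hatami and Norine~\cite{HN11}, who proved that linear inequalities between graph densities are undecidable, and to Li~\cite{Li25}, who proved an analogue for systems of linear forms in finite abelian groups. In those theorems the input is an arbitrary integer combination of densities. Here the inequality is fixed, and only the coefficients of two equations may vary. We encode the computation in the multiplicative relations between these coefficients. In fact, Theorem~\ref{thm:universal} turns any homogeneous dilation-invariant polynomial inequality for nonnegative functions into the commonness of a pair of equations.

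The uncommonness theorem of~\cite{AL24} rests on a simpler property. Call $\Psi$ \emph{positive} over $\F_p$ if $T_\Psi(f)\ge0$ for all $n$ and all $f:\F_p^n\to\R$. The key step there, \cite[Theorem 3.3]{AL24}, is that a $2\times k$ system with $k\ge 3$ and $s(\Psi)=k-1$ is not positive. This property, unlike commonness, can be classified completely. Call $\Psi$ a \emph{square} if its variables can be arranged into two tuples $x,y$ of equal length so that it is equivalent to
\[
Mx=0,\qquad My=0,\qquad Lx=Ly
\]
for some (possibly zero) matrices $M,L$ over $\F_p$.

\begin{thm}\label{thm:positive}
Let $p$ be any prime. A system $\Psi$ of any rank is positive over $\F_p$ if and only if it is a square. If $\Psi$ is not a square and every variable occurs in some equation, then $T_\Psi(f)<0$ for some $f:\F_p^n\to[-1,1]$ with $\E f=0$.
\end{thm}

This is the arithmetic counterpart of the positive graph conjecture of Antol\'in Camarena, Cs\'oka, Hubai, Lippner and Lov\'asz~\cite{ACHLL}; see also~\cite{CLV}. It contains \cite[Theorem 3.3]{AL24}, since a square of rank two either has its columns in opposite pairs or consists of two equations on disjoint sets of variables.

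Theorem~\ref{thm:main} leaves open the classification of pairs over one fixed field, that of pairs with $k$ odd and $s(\Psi)$ exactly $k-1$, and that of pairs which are Sidorenko at all densities.

\section{Preliminaries}\label{s:prelims}

Let $G=\F_p^n$ and $\hat f(r)=\E_{x\in G}f(x)e^{2\pi i\,x\cdot r/p}$. If a $t\times k$ system $\Psi$ has columns $v_1,\dots,v_k\in\F_p^t$, then Fourier inversion gives
\begin{equation}\label{e:fourier}
T_\Psi(f)=\sum_{r\in G^t}\prod_{i=1}^k\hat f(v_i\cdot r).
\end{equation}
For a tuple $\bbf=(f_1,\dots,f_k)$ we write $T_\Psi(\bbf)$ for the average of $f_1(x_1)\cdots f_k(x_k)$ over all solutions. Tensor products are defined by $(f\otimes g)(x,x')=f(x)g(x')$, and entrywise for tuples. They satisfy $T_\Psi(\bbf\otimes\bbg)=T_\Psi(\bbf)T_\Psi(\bbg)$.

We record multisets of coefficients in the group ring $\cR=\Z[\Q^\times]$. Its elements are the finite sums $A=\sum_aA(a)[a]$, with $[a][a']=[aa']$, and we identify $1$ with $[1]$. Inequalities between elements of $\cR$ are coefficientwise. The \emph{degree} $\deg A=\sum_aA(a)$ and the \emph{sum} $\sum_aaA(a)$ are ring homomorphisms. We call $A$ \emph{symmetric} if $[-1]A=A$. The symmetric elements form the ideal $(1+[-1])\cR$, and they have even degree and sum zero.

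For a function $\gamma$ on $\Q^\times$ or on $G\sm\{0\}$ we put
\[
\gamma^A(r):=\prod_a\gamma(ar)^{A(a)}
\]
whenever this is defined. Then $\gamma^{A+A'}=\gamma^A\gamma^{A'}$ and $\gamma^{AA'}=(\gamma^A)^{A'}$. We call $\gamma$ \emph{Hermitian} if $\gamma(-r)=\overline{\gamma(r)}$. In that case $\gamma^{(1+[-1])A}=|\gamma^A|^2$.

Our pairs of equations will have the following form. Let $I\subset\Q$ be finite with $|I|\ge2$, and let $\bar I=I\cup\{\infty\}$. We call the elements of $\bar I$ \emph{directions}. Given nonzero $A_j\ge0$ in $\cR$ for $j\in\bar I$, let $\Psi$ have $A_i(a)$ columns equal to $(a,ai)$ for $i\in I$, and $A_\infty(a)$ columns equal to $(0,a)$. Eliminating the variables of direction $j$ leaves an equation whose multiset of coefficients is
\[
L_\infty=\sum_{i\in I}A_i\qquad\text{or}\qquad L_j=A_\infty+\sum_{i\in I\sm\{j\}}[i-j]A_i\quad(j\in I).
\]
Up to scaling, every other nontrivial equation implied by $\Psi$ involves all $k$ variables. We write these relations as $L=\Delta A$. Thus $\Delta$ is the $\bar I\times\bar I$ matrix over $\cR$ with zero diagonal and with $\Delta_{ji}=[i-j]$ and $\Delta_{j\infty}=\Delta_{\infty j}=1$ for distinct $i,j\in I$.

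Suppose that the elements of $I$ can be reduced modulo $p$, and that their nonzero differences and the elements of each $\supp A_j$ are units modulo $p$. Let $\E f=\alpha>0$ and $\gamma=\hat f/\alpha$. For $(r,s)\ne(0,0)$, at most one of the vectors $s$ and $r+is$, $i\in I$, vanishes. Sorting the terms of~\eqref{e:fourier} accordingly gives
\begin{equation}\label{e:expansion}
\alpha^{-k}T_\Psi(f)=1+\sum_{j\in\bar I}\tau_j+R,
\end{equation}
where
\[
\tau_j=\sum_{r\ne0}\gamma^{L_j}(r),\qquad R=\sum_{r,s}\gamma^{A_\infty}(s)\prod_{i\in I}\gamma^{A_i}(r+is),
\]
and the last sum is over the pairs for which none of these vectors vanishes. The quantities $\tau_j$ and $R$ are real, since $\gamma$ is Hermitian.

\section{Main section}

We begin with Theorem~\ref{thm:positive}, whose proof is short and independent of the rest. We then show that pairs of equations can express polynomial inequalities over the multiplicative group, which is the heart of the paper. Finally we write down such an inequality for the halting problem.

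The first lemma is a variant of the argument around \cite[Lemma 3.7]{AL24}.

\begin{lem}\label{l:dominant}
Let $T_1,\dots,T_l$ be real functionals on tuples of real functions on $\F_p^n$, defined for all $n$. Suppose that each is a polynomial for fixed $n$, is multiplicative under tensor products, and equals $1$ at the all-ones tuple. If $\sum_ic_iT_i\ge0$ everywhere for some $c_1,\dots,c_l>0$, then some $T_i$ is nonnegative everywhere.
\end{lem}

\begin{proof}
By merging terms we may assume that the $T_i$ are distinct. Two functionals which differ for one $n$ differ for all larger $n$, as one sees by tensoring with the all-ones tuple. So for large $n$ the polynomials $T_i$ and $T_i\pm T_j$, $i\ne j$, are all nonzero, and there is a tuple $\bbg$ at which none of them vanishes. Say $|T_1(\bbg)|$ is the largest of the $|T_i(\bbg)|$. For any $\bbf$, apply the hypothesis to $\bbg^{\otimes2u}\otimes\bbf$, divide by $T_1(\bbg)^{2u}$ and let $u\to\infty$. This gives $T_1(\bbf)\ge0$.
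\end{proof}

Some ingredients of the next proof have precedents. Averaging over random signs and phases is used in~\cite{ACHLL,fpz}, and Hatami~\cite{H10} used tensor powers to obtain H\"older-type inequalities. The problem of placing complex conjugates arises for norming graphs and systems in~\cite{LS,CCLSV}.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Write $T=T_\Psi$. If $\Psi$ is a square, then $T(f)$ is a positive multiple of
\[
\sum_z\Big(\sum_{x:\,Mx=0,\,Lx=z}\ \prod_if(x_i)\Big)^2,
\]
so $\Psi$ is positive.

Conversely, let $\Psi$ be positive. Call a partition of $\{1,\dots,k\}$ \emph{good} if $T(\bbf)\ge0$ for every real tuple $\bbf$ such that $f_i=f_j$ whenever $i$ and $j$ lie in the same part. The partition with one part is good. Every part of a good partition has even size, since we may put $-1$ on that part and $1$ elsewhere. Fix a good partition with as many parts as possible.

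\begin{claim}
Every part has size two.
\end{claim}

\begin{proof}
Suppose that some part $S$ has $|S|\ge4$. Consider real tuples $\bbf$ whose entries agree within each part other than $S$. For $\phi:S\to S$, obtain $\bbf^\phi$ by replacing $f_i$ with $f_{\phi(i)}$ for each $i\in S$. Let $\Phi$ be the set of maps $\phi$ all of whose fibres have even size.

Take independent uniform signs $z_a$, $a\in S$, and let $Y$ be the value of $T$ when $\sum_{a\in S}z_af_a$ is put in every position of $S$. Since $Y\ge0$, we have $\E(Y\prod_az_a)\le\E Y$. This says that
\[
\sum_{\phi\text{ bijective}}T(\bbf^\phi)\le\sum_{\phi\in\Phi}T(\bbf^\phi).
\]
Applying this to $\bbf^{\otimes2u}$ and letting $u\to\infty$, we get $|T(\bbf)|\le\max_{\phi\in\Phi}|T(\bbf^\phi)|$.

Now consider the vectors $(\log|T(\bbf^\phi)|-\log|T(\bbf)|)_{\phi\in\Phi}$, for those $\bbf$ for which all the logarithms are finite. They are closed under addition, by tensoring, and they avoid the open negative orthant. By rational approximation, so does the convex cone that they generate. A separating hyperplane gives weights $\lambda_\phi\ge0$ with sum $1$ such that, for all these $\bbf$,
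\begin{equation}\label{e:holder}
|T(\bbf)|\le\prod_{\phi\in\Phi}|T(\bbf^\phi)|^{\lambda_\phi}\le\sum_{\phi\in\Phi}\lambda_\phi|T(\bbf^\phi)|.
\end{equation}

Fix $a$ in the image of some $\phi$ with $\lambda_\phi>0$. Let the entries of $\bbf$ agree within every part, including $S$, and suppose that $T(\bbf)>0$. Given a real function $g$, obtain $\bbf_\delta$ by adding $\delta g$ to the single entry $f_a$. The polynomial $\sum_\phi\lambda_\phi T(\bbf_\delta^\phi)-T(\bbf_\delta)$ in $\delta$ vanishes at $0$, and by~\eqref{e:holder} it is nonnegative near $0$. So its coefficient of $\delta^2$ is nonnegative:
\[
\sum_{\phi\in\Phi}\lambda_\phi\sum_{\substack{i<j\\ \phi(i)=\phi(j)=a}}T_{ij}(\bbf,g)\ge0,
\]
where $T_{ij}(\bbf,g)$ is $T(\bbf)$ with $g$ in positions $i$ and $j$. On tuples whose entries agree within every part, $T$ is a nonzero nonnegative polynomial, so the condition $T(\bbf)>0$ can be dropped by continuity. Lemma~\ref{l:dominant} gives a pair $\{i,j\}\subset S$ with $T_{ij}\ge0$ everywhere. Splitting this pair off from $S$ yields a good partition with more parts, a contradiction.
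\end{proof}

Thus $k=2u$ and the variables are grouped into $u$ pairs. Let $g_1,\dots,g_u:\F_p\to\C$. For each of the $2^u$ ways $o$ of ordering the pairs internally, let $T_o$ be the value of $T$ with $g_i$ in the first position of the $i$th pair and $\overline{g_i}$ in the second. Put the real function $2\operatorname{Re}(z_ig_i^{\otimes v})$ in both positions of the $i$th pair, and average over independent uniform $z_i\in S^1$. This gives $\sum_oT_o^v\ge0$ for all $v\ge1$. Hence $\sum_o(1-T_o\zeta)^{-1}$ has nonnegative Taylor coefficients in $\zeta$. By Pringsheim's theorem, a power series with nonnegative coefficients and finite radius of convergence $\varrho>0$ is singular at $\zeta=\varrho$. So either all $T_o$ vanish or one of them is real and positive.

It follows that $\prod_o\operatorname{Im}T_o$ vanishes identically as a polynomial in the real and imaginary parts of the values of the $g_i$. Therefore one factor vanishes identically. Use this ordering to write the variables as $(x,y)$, and let $\cV\subset\F_p^u\times\F_p^u$ be the solution space. Then
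\[
\sum_{(x,y)\in\cV}\prod_ig_i(x_i)\overline{g_i(y_i)}
\]
always equals its conjugate. Comparing monomials, we see that $(x,y)\in\cV$ implies $(y,x)\in\cV$.

Next choose a solution $(x^*,y^*)$ over some $\F_p^n$ whose $n$ coordinates span $\cV$. In both positions of the $i$th pair put $1_{x_i^*}+z_i1_{y_i^*}$ if $x_i^*\ne y_i^*$, and $1_{x_i^*}$ otherwise, where the $z_i$ are independent uniform signs. The value of $T$ is always nonnegative, and it is positive when all $z_i=1$. So its mean is positive. Only solutions $(x,x)$ with $x_i\in\{x_i^*,y_i^*\}$ contribute to the mean, so such a solution exists. After exchanging the names of the two variables in some pairs, which preserves the symmetry of $\cV$, we may assume that it is $(x^*,x^*)$. By linearity, $(x,y)\in\cV$ then implies $(x,x)\in\cV$, and by symmetry also $(y,y)\in\cV$. With $U=\{x:(x,x)\in\cV\}$ and $W=\{x:(x,0)\in\cV\}$ we obtain
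\[
\cV=\{(x,y):x,y\in U,\ x-y\in W\}.
\]
Taking $\ker M=U$ and $\ker L=W$ shows that $\Psi$ is a square.

For the last assertion, let $\Psi$ have rank $t$ and no zero column. Define $f_0$ on $\F_p^t$ by $\hat f_0(0)=0$ and $\hat f_0=1$ elsewhere. All terms of~\eqref{e:fourier} are then nonnegative, and a basis $r$ of $\F_p^t$ contributes $1$. So if $T(f)<0$, a small positive multiple of $f\otimes f_0$ is as required.
\end{proof}

We turn to commonness. Let $H$ be a nonzero homogeneous integer polynomial of positive degree in variables $x_{u,c}$, where $1\le u\le h$ and $1\le c\le Q$. Let $\mathcal G$ be $\Q_{>0}$, or $\F_p^\times$ with $p>Q$. For functions $x_1,\dots,x_h$ on $\mathcal G$, write $H[x](r)$ for the value of $H$ at $x_{u,c}=x_u(cr)$. We say that $H$ is \emph{nonnegative over $\mathcal G$} if
\[
\sum_{r\in\mathcal G}H[x](r)\ge0\qquad\text{for all finitely supported }x_1,\dots,x_h:\mathcal G\to[0,\infty).
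\]

\begin{thm}\label{thm:universal}
Given such an $H$, a rational $\eps\in(0,1/4]$ and $\iota\in\{0,1\}$, one can compute an integer $p_0>Q$ and a translation-invariant $2\times k$ integer system $\Psi$, with $k\equiv\iota\pmod2$ and $s(\Psi)\ge(1-\eps)k$, such that the following hold.
\begin{enumerate}
\item If $p\ge p_0$ and $H$ is nonnegative over $\F_p^\times$, then $T_\Psi(f)\ge(\E f)^k$ for all $n$ and all $f:\F_p^n\to[0,1]$ with $\eps\Var f\le(\E f)^2$.
\item If $H$ is not nonnegative over $\Q_{>0}$, then for every large prime $p$ there is $f:\F_p\to\R$ with $\E f=0$ such that, for each $\alpha>0$, we have $T_\Psi(\alpha+\delta f)<\alpha^k$ whenever $|\delta|>0$ is small enough.
\end{enumerate}
\end{thm}

Here is the plan. Each monomial of $H$ will appear in some of the terms $\tau_j$ of~\eqref{e:expansion}, multiplied by a nonnegative weight. We arrange this by solving $L=\Delta A$ over $\cR$ and then adding a large background to $A$, which makes its multiplicities nonnegative. The background produces the weights, and the difficulty is that they depend on both $j$ and $r$. We use four of the $\tau_j$ to form the difference between an arithmetic mean and a geometric mean. This difference vanishes when the weights are constant, and it pays for their variation when they are not.

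\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Write $H=\sum_{l=1}^m\eta_lX_l$, where $\eta_l=\pm1$ and the $X_l$ are monomials, repeated as necessary. Put $X_0=1$ and $\eta_0=-1$. Fix an integer $\Lambda\ge\max(136mQ^3,1/\eps)$, and let $M=\Lambda m$ and $N=400M^2$.

\medskip\noindent
\emph{The background.} For $i\in\Z+\frac12$ let
\[
\nu(i)=\max\big(0,\min(N,\,N+M-\tfrac12-|i|)\big).
\]
Let $I=\supp\nu$, and let $I_0=\{i\in I:|i|<M\}$ be the set of $2M$ points at which $\nu=N$. Put $j_*=M+\frac12$, so that $\nu(j_*)=N-1$. The total $K=\sum_i\nu(i)=N^2+(2M-1)N$ lies between $N^2$ and $2N^2$. Let $Z=\{1,\dots,2M\}\cup\{N,\dots,N+2M-1\}$, and define
\[
V=100M\sum_{a\in Z}[a],\qquad B_j=V+\sum_{i\in I\sm\{j\}}\nu(i)\big[|i-j|\big]\quad(j\in I).
\]
Then $\deg V=N$, $\deg B_j=K+N-\nu(j)$ and $B_{-j}=B_j$. Let $\cB=\{2B_j-B_{j'}:j,j'\in I_0\}$. This set contains $B_j$ for each $j\in I_0$, and all its members have degree $K$.

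\begin{claim}\label{c:background}
Let $B,B'\in\cB$. Then $B\ge0$, $\supp B=\{1,\dots,N+2M-1\}$, and $B(a)\ge N$ for all positive integers $a\le N/2$. Moreover $|B'(a)-B(a)|\le B(a)/4$ for all $a$.
\end{claim}

\begin{proof}
For $j\in I_0$ and integers $a\ge1$ we have $B_j(a)=V(a)+\nu(a+j)+\nu(a-j)$. This equals $2(N+M-a)-1$ if $2M<a<N$, and $0$ if $a\ge N+2M$. So all members of $\cB$ agree outside $Z$. Since $\nu$ is $1$-Lipschitz, $|B_j(a)-B_{j'}(a)|\le4M$ for $j,j'\in I_0$. For $a\in Z$ and $B=2B_j-B_{j'}$ it follows that
\[
B(a)\ge96M+\nu(a+j)+\nu(a-j)\qquad\text{and}\qquad|B'(a)-B(a)|\le12M.
\]
Finally, $\nu(a\pm j)\ge N/2$ when $1\le a\le N/2$.
\end{proof}

\noindent
\emph{The monomials.} Let $\kappa=(2K)^{-K-1}$, and choose an integer $P\ge2(N+M)$ such that
\begin{equation}\label{e:P}
\eps^{-1}\big(\eps(P-1)\big)^{1-P}\le\kappa.
\end{equation}
Let $\Gamma\le\Q_{>0}$ be generated by the primes up to $P$. It contains $1,\dots,Q$ and $|i-j|$ for all distinct $i,j\in I$. Fix a prime $q>P$, and put
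\[
p_0=q+1,\qquad\Omega=\bigcup_{u=0}^{h+1}\pm q^u\Gamma,\qquad W_u=[q^u]-1,\qquad W=W_{h+1}.
\]
If $X_l=\prod x_{u,c}^{d_{u,c}}$, let $S_l=(1+[-1])\sum_{u,c}d_{u,c}[c]W_u$. In particular $S_0=0$.

We assign a target $U_j\in\cR$ to each $j\in I_0$, using each direction exactly once.
\begin{itemize}
\item For each $l\ge0$ with $\eta_l=-1$, take three directions $j_l,-j_l,j_l'$. Set $U_{j_l}=U_{-j_l}=W+S_l$ and $U_{j_l'}=(1+[-1])W+S_l$.
\item For each $l$ with $\eta_l=1$, take one direction $j_l$ and set $U_{j_l}=S_l$. In this case we also write $j_l'=j_l$.
\item The remaining directions form a set $I_1$ of size at least $2M-3(m+1)\ge\Lambda m$. Give them labels $l(j)\in\{1,\dots,m\}$, using each label at least $\Lambda$ times, and set $U_j=2S_{l(j)}$.
\end{itemize}
We also set $U_{j_*}=0$. Every target has degree zero.

\begin{claim}\label{c:solve}
One can compute $D\in\cR$ of odd degree, supported on $\pm\Gamma$, and a vector $F\in\cR^{\bar I}$ with entries supported on $\Omega$, such that
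\begin{itemize}
\item[(a)] $(\Delta F)_\infty=0$, and $(\Delta F)_j=DU_j$ for $j\in I_0\cup\{j_*\}$;
\item[(b)] $(\Delta F)_j$ is symmetric for all other $j$;
\item[(c)] every $F_j$ has sum zero, and $\deg F_\infty\equiv\iota\pmod2$.
\end{itemize}
\end{claim}

\begin{proof}
Let $J=I_0\cup\{j_*,\infty\}$. Let $\Delta_I,\Delta_J$ be the principal submatrices of $\Delta$ on $I$ and $J$, with determinants $D_I,D_J$. Applying $\deg$ entrywise to $\Delta_J$ gives the matrix with zeros on the diagonal and ones elsewhere. As $|J|$ is even, $\deg D_J=1-|J|$ is odd. The same holds for $D_I$.

For $j\in I$, let $t_j=1$ if $j=\pm j_l$ for some $l$ with $\eta_l=-1$, and let $t_j=0$ otherwise. Then $t_{-j}=t_j$, and $U_j-t_jW$ is symmetric for $j\in J\sm\{\infty\}$. Define $F'$ by
\[
F'_\infty=\iota D_I,\qquad(F'_i)_{i\in I}=\adj(\Delta_I)\,(t_jW-\iota)_{j\in I}.
\]
Then $(\Delta F')_j=D_It_jW$ for $j\in I$. Conjugating $\Delta_I$ by the permutation $i\mapsto-i$ multiplies it by $[-1]$, and so multiplies its adjugate by $[-1]^{|I|-1}=[-1]$. Hence $F'_{-i}=[-1]F'_i$, and $(\Delta F')_\infty=\sum_{i\in I}F'_i$ is symmetric.

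Define $v\in\cR^J$ by $v_\infty=-(\Delta F')_\infty$ and $v_j=D_I(U_j-t_jW)$ otherwise. Let $F''$ equal $\adj(\Delta_J)v$ on $J$ and vanish elsewhere. The entries of $v$ are symmetric, and hence so are those of $F''$ and $\Delta F''$. Also $(\Delta F'')_j=D_Jv_j$ for $j\in J$. The element $2+[-2]$ has degree three and sum zero. So
\[
F=(2+[-2])(D_JF'+F''),\qquad D=(2+[-2])D_ID_J
\]
satisfy (a), (b) and (c). The assertions about supports hold because the entries of $\Delta$ are supported on $\pm\Gamma$.
\end{proof}

\noindent
\emph{The system.} Choose $C'\ge0$ supported on $\Gamma$, with $C'(a)\ge1$ for $a=1,\dots,P$, so large that
\[
C:=(1+[-1])\,C'\sum_{u=0}^{h+1}[q^u]
\]
satisfies
\begin{equation}\label{e:Cbig}
|F_j(a)|\le C(a)/|\bar I|\qquad\text{for all }j\in\bar I\text{ and }a\in\Q^\times.
\end{equation}
Let $\Psi$ be the system of Section~\ref{s:prelims} with
\[
A_i=\nu(i)C+F_i\quad(i\in I),\qquad A_\infty=VC+F_\infty.
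\]
These elements are nonzero and nonnegative by~\eqref{e:Cbig}. We make the coefficients integral by multiplying both equations by a product of primes up to $P$. For $p\ge p_0$ this does not change the system, and~\eqref{e:expansion} applies. Since $C$ is symmetric,
\begin{equation}\label{e:L}
L_\infty=KC,\qquad L_j=B_jC+(\Delta F)_j\quad(j\in I).
\end{equation}

By Claim~\ref{c:solve}(c), $\Psi$ is translation-invariant, and $k=(K+N)\deg C+\deg F_\infty$ has the parity of $\iota$. Write $\bar I_0=I_0\cup\{\infty\}$. For $j\in\bar I_0$, the equation $L_j$ has length $K\deg C$. Every other $L_j$ is symmetric. It is also longer, since $\deg B_j\ge K+1$ and $|\deg(\Delta F)_j|<\deg C$ by~\eqref{e:Cbig}. Thus $s(\Psi)=K\deg C$ and
\[
k-s(\Psi)\le(N+1)\deg C\le2k/N\le\eps k.
\]

Given a Hermitian function $\gamma$, define
\[
y=\gamma^C,\qquad x_u=|\gamma^{DW_u}|^2\quad(1\le u\le h),\qquad\xi=\gamma^{DW},
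\]
and abbreviate $X_l[x]$ to $X_l$, so that $\gamma^{DS_l}=X_l$. Wherever the values of $\gamma$ involved are nonzero, \eqref{e:L} and Claim~\ref{c:solve}(a) give
\begin{equation}\label{e:identity}
\begin{split}
\sum_{j\in\bar I_0}\gamma^{L_j}=y^K&+\sum_{l:\,\eta_l=-1}\Big(2y^{B_{j_l}}\xi+y^{B_{j_l'}}|\xi|^2\Big)X_l\\
&+\sum_{l:\,\eta_l=1}y^{B_{j_l}}X_l+\sum_{j\in I_1}y^{B_j}X_{l(j)}^2.
\end{split}
\end{equation}
Both parts of the theorem will be deduced from this identity.

\medskip\noindent
\emph{Proof of (i).} We may assume that $\E f>0$. The function $\gamma=\hat f/\E f$ on $G\sm\{0\}$ is Hermitian, and it satisfies $|\gamma|\le1$ and $\sum_r|\gamma(r)|^2\le1/\eps$. We show that $\sum_j\tau_j+R\ge0$ for every $\gamma$ with these three properties. By continuity we may assume that $\gamma$ has no zeros, so that $0<y\le1$. Sums over $r$ alone run over $G\sm\{0\}$.

Put $B=2B_{j_0}-B_{j_0'}$, and define the following functions of $r$:
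\begin{gather*}
w=y^B,\qquad\mu=\sqrt w,\qquad\sigma=\max_{B'\in\cB}\big|\log(y^{B'}/w)\big|,\\
\rho(r)=\mu(r)-\min_{1\le c,c'\le Q}\mu(cr/c'),\qquad\cD(r)=\frac1K\sum_aB(a)y(ar)^K-w(r).
\end{gather*}
Then $0\le\rho\le\mu$, and $\cD\ge0$ by the AM--GM inequality. Dilations permute $G\sm\{0\}$, so $\sum_r\cD=\sum_r(y^K-w)$. The functions $\sigma$ and $\rho$ measure how the weights vary with $j$ and with $r$, and $\cD$ controls both.

\begin{claim}\label{c:defect}
We have $w(e^{2\sigma}-1)^2\le2\cD$ pointwise, and $\sum_r\rho^2\le32Q^3\sum_r\cD$.
\end{claim}

\begin{proof}
Let $B'\in\cB$. By Claim~\ref{c:background}, the elements $B^\pm=B\pm4(B'-B)$ are nonnegative and have degree $K$. By AM--GM, $y^{B^\pm}(r)\le K^{-1}\sum_aB^\pm(a)y(ar)^K$. Averaging over the two signs and maximising over $B'$ gives $w\cosh4\sigma\le w+\cD$. The first assertion follows, because
\[
(e^{2\sigma}-1)^2\le(e^{2\sigma}-e^{-2\sigma})^2=2(\cosh4\sigma-1).
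\]

For the second, let $z=y^{K/2}$. By AM--GM, $K^{-1}\sum_aB(a)z(ar)\ge\mu(r)$. Expanding the square therefore gives $K^{-1}\sum_aB(a)(z(ar)-\mu(r))^2\le\cD(r)$. By Claim~\ref{c:background} and $K\le2N^2$,
\begin{equation}\label{e:window}
\sum_{a=1}^{N/2}(z(ar)-\mu(r))^2\le2N\cD(r).
\end{equation}
Let $1\le c,c'\le Q$. There are at least $N/(4Q)$ positive integers $a\le N/(2Q)$, and for each of them
\[
(\mu(cr)-\mu(c'r))^2\le2\big(z(ac'\cdot cr)-\mu(cr)\big)^2+2\big(z(ac\cdot c'r)-\mu(c'r)\big)^2.
\]
Summing over these $a$ and using~\eqref{e:window} at $cr$ and $c'r$, we get
\[
(\mu(cr)-\mu(c'r))^2\le16Q\big(\cD(cr)+\cD(c'r)\big).
\]
Hence $\sum_r\rho^2\le\sum_{c,c'}\sum_r(\mu(c'r)-\mu(cr))^2\le32Q^3\sum_r\cD$.
\end{proof}

\begin{claim}\label{c:shortest}
$\sum_{j\in\bar I_0}\tau_j\ge\frac12\sum_r\cD$.
\end{claim}

\begin{proof}
Let $w_l=y^{2B_{j_l}-B_{j_l'}}$, so that $w_0=w$. Completing the square gives
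\[
2y^{B_{j_l}}\operatorname{Re}\xi+y^{B_{j_l'}}|\xi|^2\ge-w_l.
\]
We take real parts in~\eqref{e:identity} and sum over $r$. The term $y^K$ combines with the term $l=0$, and we obtain
\begin{equation}\label{e:lower}
\sum_{j\in\bar I_0}\tau_j\ge\sum_r\Big(\cD+\sum_{l=1}^m\big(\eta_lw_lX_l+\Lambda e^{-\sigma}wX_l^2\big)\Big).
\end{equation}

Let $\omega(r)=\min_{1\le c\le Q}w(r/c)$, and let $d$ be the degree of $H$. The set $G\sm\{0\}$ is a disjoint union of copies of $\F_p^\times$, so we may apply the hypothesis on $H$ to the functions $\omega^{1/d}x_u$. This gives
\begin{equation}\label{e:hyp}
\sum_r\sum_{l=1}^m\eta_l\omega_lX_l\ge0,
\end{equation}
where $\omega_l(r)$ is a weighted geometric mean of the numbers $\omega(cr)$, $1\le c\le Q$. Each of these numbers lies between $(\mu(r)-\rho(r))^2$ and $w(r)$. Hence $0\le w-\omega_l\le2\mu\rho$. Also $|w_l-w|\le(e^\sigma-1)w$. Using $\rho\le\mu$, we deduce that
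\[
e^\sigma|w_l-\omega_l|/\mu\le\mu(e^\sigma-1)(e^\sigma+2)+2\rho\le2\mu(e^{2\sigma}-1)+2\rho.
\]
By Claim~\ref{c:defect} it follows that $e^\sigma(w_l-\omega_l)^2/w\le16\cD+8\rho^2$. Completing the square in $X_l$ now gives
\[
\eta_l(w_l-\omega_l)X_l+\Lambda e^{-\sigma}wX_l^2\ge-\frac{e^\sigma(w_l-\omega_l)^2}{4\Lambda w}\ge-\frac{4\cD+2\rho^2}{\Lambda}.
\]
Combining this with~\eqref{e:lower}, \eqref{e:hyp} and Claim~\ref{c:defect}, we conclude that
\[
\sum_{j\in\bar I_0}\tau_j\ge\Big(1-\frac{m(4+64Q^3)}{\Lambda}\Big)\sum_r\cD\ge\frac12\sum_r\cD.\qedhere
\]
\end{proof}

For $j\notin\bar I_0$ we have $\tau_j\ge0$, since $L_j$ is symmetric. So (i) follows from Claim~\ref{c:shortest} and the next claim.

\begin{claim}\label{c:remainder}
$|R|\le\frac12\sum_r\cD+\tau_{j_*}$.
\end{claim}

\begin{proof}
Let $y$ attain its maximum $y_0\le1$ at $r_0$. We show that $\kappa y_0^{K+1}$ lies between the two sides.

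The points $2r,\dots,Pr$ are distinct, as $p>P$. By the choice of $C'$ and AM--GM,
\[
y(r)\le\prod_{a=1}^P|\gamma(ar)|^2\le|\gamma(r)|^2\big(\eps(P-1)\big)^{1-P}.
\]
So $\sum_ry\le\kappa$ by~\eqref{e:P}. By~\eqref{e:Cbig} and $|\gamma|\le1$, we have $|\gamma^{A_i}|\le y^{\nu(i)-1/|\bar I|}$ for $i\in I$, and $|\gamma^{A_\infty}|\le y_0^{N-1/|\bar I|}$. These exponents sum to $K+N-1$. In each term of $R$ we keep the two factors $y(r+s/2)$ and $y(r-s/2)$, and bound the others using $y\le y_0$. Since $(r,s)\mapsto(r+s/2,r-s/2)$ is injective,
\[
|R|\le y_0^{K+N-3}\Big(\sum_ry\Big)^2\le\kappa y_0^{K+1}.
\]

If $w(r_0)\le y_0^K/(2K)$, then $B(1)\ge1$ gives $\frac12\cD(r_0)\ge y_0^K/(4K)\ge\kappa y_0^{K+1}$. Suppose instead that $w(r_0)>y_0^K/(2K)$. We have $L_{j_*}=B_{j_*}C$, where $B_{j_*}$ has degree $K+1$ and is supported on $\{1,\dots,N+2M-1\}=\supp B$. Thus $B_{j_*}\le(K+1)B$, and
\[
\tau_{j_*}\ge y^{B_{j_*}}(r_0)=y_0^{K+1}(y/y_0)^{B_{j_*}}(r_0)\ge y_0^{K+1}\big(w(r_0)/y_0^K\big)^{K+1}\ge\kappa y_0^{K+1}.\qedhere
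\]
\end{proof}

\noindent
\emph{Proof of (ii).} Take finitely supported $x_u\ge0$ on $\Q_{>0}$ with $\sum_rH[x](r)<0$. The sum splits over the cosets of $\Gamma$, so after a dilation we may assume that the $x_u$ are supported on $\Gamma$. We identify $\Gamma$ with a lattice $\Z^d$. Repeating $x$ along a sufficiently sparse sublattice of finite index gives periodic functions for which $H[x]$ has negative mean. Add a small positive constant to these functions, and then multiply them by a small positive constant. Since the $X_l^2$ have larger degree than $H$, we obtain periodic functions $x_u:\Gamma\to(0,\infty)$ such that
\begin{equation}\label{e:mean}
H[x]+\sum_{j\in I_1}X_{l(j)}[x]^2\quad\text{has negative mean on }\Gamma.
\end{equation}

The element $D^+=\sum_aD(a)[|a|]$ has odd degree, so it is nonzero. As $\R[\Gamma]$ is an integral domain, multiplication by $D^+$ is injective on it, and the transpose map on $\R^\Gamma$ is therefore surjective. So there are $v_1,\dots,v_h:\Gamma\to\R$ with
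\[
\sum_aD^+(a)v_u(ar)=\tfrac12\log x_u(r)\qquad\text{for all }r\in\Gamma.
\]
Let $v_0=v_{h+1}=0$, and let $\bar v$ be the average of $v_0,\dots,v_{h+1}$. Define a real even function $\gamma$ on $\Q^\times$, vanishing outside $\Omega$, by
\[
\gamma(\pm q^ur)=e^{v_u(r)-\bar v(r)}\quad(0\le u\le h),\qquad\gamma(\pm q^{h+1}r)=-e^{-\bar v(r)}\qquad(r\in\Gamma).
\]
On $\Gamma$ we then have
\[
\gamma^C=1,\qquad|\gamma^{DW_u}|^2=x_u,\qquad\gamma^{DW}=(-1)^{\deg D}=-1.
\]
By~\eqref{e:identity}, the sum $\sum_{j\in\bar I_0}\gamma^{L_j}$ agrees on $\Gamma$ with the function in~\eqref{e:mean}. Each summand is, up to sign, a monomial in dilates of the $x_u$, and so is bounded. The summands are even. They vanish outside $\pm\Gamma$, because $\supp A_i=\supp C$ for $i\in I$, and hence every $\supp L_j$ meets both $\pm\Gamma$ and $\pm q^{h+1}\Gamma$.

Let $\gamma_b$ agree with $\gamma$ at the points $\pm q^ur$ with $r\in\{-b,\dots,b\}^d$, and vanish elsewhere. Since $L_j\ge0$, each $\gamma_b^{L_j}(r)$ equals either $\gamma^{L_j}(r)$ or $0$. For all but $O(b^{d-1})$ points $r\in\Gamma$, it equals $\gamma^{L_j}(r)$ if $r$ lies in the box and $0$ otherwise. So~\eqref{e:mean} allows us to fix $b$ with
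\[
\theta:=\sum_{j\in\bar I_0}\sum_{r\in\Q^\times}\gamma_b^{L_j}(r)<0.
\]

Let $p\ge p_0$ be so large that reduction modulo $p$ injects the finite set of numbers $ra'/a$, with $r\in\supp\gamma_b$ and $a,a'\in\{1\}\cup\bigcup_j\supp L_j$, into $\F_p^\times$. Let $\hat f$ be the reduction of $\gamma_b$, extended by zero. Then $f:\F_p\to\R$ has mean zero. Any $r$ with $\hat f^{L_j}(r)\ne0$ is the reduction of some $r'/a$ with $r'\in\supp\gamma_b$ and $a\in\supp L_j$, so $\sum_{j\in\bar I_0}\sum_{r\in\F_p^\times}\hat f^{L_j}(r)=\theta$. The remaining $\tau_j$ and $R$ have degree greater than $s(\Psi)$ in the Fourier coefficients. Hence~\eqref{e:expansion} gives
\[
\alpha^{-k}T_\Psi(\alpha+\delta f)=1+\theta\,(\delta/\alpha)^{s(\Psi)}+O\big(|\delta|^{s(\Psi)+1}\big)\qquad\text{as }\delta\to0.
\]
Since $s(\Psi)=K\deg C$ is even, this proves (ii), and with it the theorem.
\end{proof}

It remains to supply the polynomial. We use the standard description of a computation by local rules, with weights that grow geometrically in time.

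\begin{lem}\label{l:machine}
Given a Turing machine $\cM$, one can compute a homogeneous integer polynomial $H$ of degree five, with $Q=24$, such that the following holds. If $\cM$ halts, then $H$ is not nonnegative over $\Q_{>0}$. If $\cM$ does not halt, then $H$ is nonnegative over $\F_p^\times$ for every prime $p>24$.
\end{lem}

\begin{proof}
We may assume that $\cM$ has tape cells $1,2,\dots$, that it starts at cell $1$ in a non-halting state, and that it never moves off the tape. Our \emph{symbols} are the tape symbols, the \emph{heads} (pairs of a state and a tape symbol), two markers $\vdash$ and $\dashv$, and a seed $*$. A \emph{fact} $(a,i,t)$ says that the symbol $a$ is in position $i$ at time $t$. A \emph{rule} with centre $(i,t)$ has premises at time $t$, and derives one symbol in position $i+j$ at time $t+1$, for an \emph{offset} $j\in\{-1,0,1,2\}$. We take the following finite list of rules, each of which may be applied with any centre.
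\begin{itemize}
\item From $*$ in position $i$, derive $\vdash$, the initial head and $\dashv$ at offsets $0,1,2$ respectively.
\item Let $abc$ be a word in which $b$ is a tape symbol or head, $a$ is one of these or $\vdash$, and $c$ is one of these or $\dashv$. Suppose that it contains at most one head and no halting state. From $a,b,c$ in positions $i-1,i,i+1$, derive at offset $0$ the symbol that replaces $b$ after one step of $\cM$.
\item From the same premises, derive $\vdash$ at offset $-1$ if $a={\vdash}$. If $c={\dashv}$, derive $\dashv$ at offset $1$, unless $b$ is a head that moves right. In that case derive the new head, reading a blank, at offset $1$ and $\dashv$ at offset $2$.
\end{itemize}

Let $\mathcal F$ consist of $(*,0,0)$ and all facts derived from it. Up to and including the time of halting, the facts at time $t\ge1$ spell out, between the markers, the configuration of $\cM$ after $t-1$ steps. Their positions lie between $0$ and $t+1$. So if $\cM$ does not halt, $\mathcal F$ contains facts at all times.

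If $\cM$ halts, then $\mathcal F$ is finite. Indeed, from the time of halting onwards the rules only copy symbols within the final interval of positions. The position of the head becomes empty at the next step. After that, a position is occupied only if it and its neighbours in the interval were occupied one step earlier. So the gap spreads until nothing is left.

Take one function $x_a$ for each symbol $a$. To a rule with premises $a,b,c$ which derives $d$ at offset $j$, associate the expression
\[
x_a(r/2)\,x_b(r)\,x_c(2r)\,\big(x_d(3\cdot2^jr)-4x_b(r)\big)^2.
\]
For a rule with premise $*$, use $x_*(r)^3(x_d(3\cdot2^jr)-4x_*(r))^2$ instead. Let $\Pi(r)$ be the sum of these expressions over all rules, and define $H$ by
\[
H[x](r)=\Pi(2r)-x_*(2r)^5.
\]
Only integer dilations between $1$ and $24$ occur, and $\sum_rH[x]=\sum_r\Pi-\sum_rx_*^5$.

Suppose that $\cM$ halts. Put $x_a(2^i3^t)=4^t$ for $(a,i,t)\in\mathcal F$, and let all other values be zero. These functions on $\Q_{>0}$ have finite support, and $\Pi=0$ because $\mathcal F$ is closed under the rules. So $\sum_rH[x]=-1$.

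Suppose that $\cM$ does not halt, and let the $x_a$ be nonnegative functions on $\F_p^\times$. Fix $r$ with $\lambda:=x_*(r)>0$. Call $(a,i,t)\in\mathcal F$ \emph{large} if $x_a(2^i3^tr)\ge2^t\lambda$. The seed is large. Not every fact is large, since the $x_a$ are bounded and $\mathcal F$ contains facts at all times. Take an earliest fact that is not large. It is derived from large premises by a rule with some centre $(i,t)$, where $0\le i\le t+1$. For this rule, the quantity being squared has absolute value at least $4\cdot2^t\lambda-2^{t+1}\lambda$. Hence
\[
\Pi(2^i3^tr)\ge(2^t\lambda)^3(2^{t+1}\lambda)^2=4\cdot32^t\lambda^5.
\]
It follows that for every $r\in\F_p^\times$,
\[
x_*(r)^5\le\sum_{t\ge0}\sum_{i=0}^{t+1}\frac{\Pi(2^i3^tr)}{4\cdot32^t}.
\]
Summing over $r$ and using $\sum_{t\ge0}(t+2)32^{-t}<4$, we get $\sum_rx_*^5\le\sum_r\Pi$, as required.
\end{proof}

The results stated in the introduction now follow.

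\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:universal} to the polynomial of Lemma~\ref{l:machine}.

Suppose that $\cM$ does not halt, and let $p\ge p_0$. Then $T_\Psi(f)\ge\alpha^k$ for all $f:\F_p^n\to[0,1]$ with mean $\alpha$ and $\eps\Var f\le\alpha^2$. This condition holds if $\alpha\ge\eps$, because $\Var f\le\alpha$. It also holds if $\|f-\alpha\|_\infty\le\alpha$, so $\Psi$ is locally Sidorenko. For commonness we may assume that $\alpha\le1/2$. If $\alpha\ge\eps$, then
\[
T_\Psi(f)+T_\Psi(1-f)\ge\alpha^k+(1-\alpha)^k\ge2^{1-k}.
\]
If $\alpha<\eps$, then already $T_\Psi(1-f)\ge(3/4)^k\ge2^{1-k}$.

Suppose that $\cM$ halts, let $p$ be large, and take $f$ from Theorem~\ref{thm:universal}(ii). For all small $\delta>0$, both $T_\Psi(\frac12+\delta f)$ and $T_\Psi(\frac12-\delta f)$ are less than $2^{-k}$. So $\Psi$ is neither common nor locally Sidorenko.
\end{proof}

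\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first assertion follows from Theorem~\ref{thm:main} and the undecidability of the halting problem. For the second, suppose that $p_\Psi$ is computable. Given $\cM$, compute $H$, $\Psi$ and $p_0$ as above, and a prime $p\ge\max(p_0,p_\Psi)$. If $\cM$ does not halt, then $H$ is nonnegative over $\F_p^\times$. If $\cM$ halts, then $\Psi$ is uncommon over $\F_p$. By Theorem~\ref{thm:universal}(i) and the deduction of commonness just given, $H$ is then not nonnegative over $\F_p^\times$. Nonnegativity over $\F_p^\times$ is a polynomial inequality in finitely many real variables, so it is decidable by Tarski's theorem~\cite{tarski}. This would decide whether $\cM$ halts, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A22} D.~Altman. Local aspects of the Sidorenko property for linear equations. arXiv:2210.17493, 2022.

\bibitem{AL24} D.~Altman and A.~Liebenau. On the uncommonness of minimal rank-2 systems of linear equations. arXiv:2404.18908, 2024.

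\bibitem{ACHLL} O.~Antol\'in Camarena, E.~Cs\'oka, T.~Hubai, G.~Lippner, and L.~Lov\'asz. Positive graphs. arXiv:1205.6510, 2012.

\bibitem{ccs07} P.~Cameron, J.~Cilleruelo, and O.~Serra. On monochromatic solutions of equations in groups. \emph{Rev. Mat. Iberoam.}, 23:385--395, 2007.

\bibitem{CCLSV} S.~Cho, D.~Conlon, J.~Lee, J.~Skokan, and L.~Versteegen. On norming systems of linear equations. arXiv:2411.18389, 2024.

\bibitem{CLV} D.~Conlon, J.~Lee, and L.~Versteegen. Around the positive graph conjecture. arXiv:2404.17467, 2024.

\bibitem{DLZ24} D.~Dong, A.~Li, and Y.~Zhao. Uncommon linear systems of two equations. arXiv:2404.17005, 2024.

\bibitem{fpz} J.~Fox, H.~T. Pham, and Y.~Zhao. Common and Sidorenko linear equations. \emph{Q. J. Math.}, 72:1223--1234, 2021.

\bibitem{goodman} A.~W. Goodman. On sets of acquaintances and strangers at any party. \emph{Amer. Math. Monthly}, 66:778--783, 1959.

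\bibitem{H10} H.~Hatami. Graph norms and Sidorenko's conjecture. \emph{Israel J. Math.}, 175:125--150, 2010.

\bibitem{HN11} H.~Hatami and S.~Norine. Undecidability of linear inequalities in graph homomorphism densities. \emph{J. Amer. Math. Soc.}, 24:547--565, 2011.

\bibitem{KLM22} N.~Kam\v{c}ev, A.~Liebenau, and N.~Morrison. On uncommon systems of equations. arXiv:2106.08986, 2021.

\bibitem{KLM23} N.~Kam\v{c}ev, A.~Liebenau, and N.~Morrison. Towards a characterisation of Sidorenko systems. arXiv:2107.14413, 2021.

\bibitem{KLP} D.~Kr\'al', A.~Lamaison, and P.~P. Pach. Common systems of two equations over the binary field. In \emph{Discrete Mathematics Days}, 2022.

\bibitem{LS} J.~Lee and A.~Sidorenko. On graph norms for complex-valued functions. \emph{J. Lond. Math. Soc.}, 106:1501--1538, 2022.

\bibitem{Li25} Y.~Li. Undecidability of polynomial inequalities in subset densities and additive energies. arXiv:2505.07378, 2025.

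\bibitem{openai} OpenAI. A counterexample to Sidorenko's conjecture. Preprint, github.com/openai/math, 2026.

\bibitem{sw17} A.~Saad and J.~Wolf. Ramsey multiplicity of linear patterns in certain finite abelian groups. \emph{Q. J. Math.}, 68:125--140, 2017.

\bibitem{sid93} A.~Sidorenko. A correlation inequality for bipartite graphs. \emph{Graphs Combin.}, 9:201--204, 1993.

\bibitem{tarski} A.~Tarski. \emph{A Decision Method for Elementary Algebra and Geometry}. University of California Press, 1951.

\bibitem{thomason} A.~Thomason. A disproof of a conjecture of Erd\H{o}s in Ramsey theory. \emph{J. London Math. Soc.}, 39:246--255, 1989.

\end{thebibliography}

\end{document}
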